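\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks, linkcolor=black, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Aut}{Aut}
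\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cores}

\title{Holomorphic 1-forms without zeros and birational variation of uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over every elliptic curve we construct a smooth projective family of uniruled eightfolds in which each stable birational type occurs only finitely often. Hence the birational isotriviality of smooth families over elliptic curves does not extend to negative Kodaira dimension. The same construction gives a smooth projective ninefold with a holomorphic 1-form without zeros such that no finite \'etale cover is stably birational to a variety with a smooth morphism to a positive-dimensional abelian variety. The structure theorems of Hao--Schreieder and of Pietig for threefolds therefore fail in every dimension $n\geq 9$, even up to finite \'etale covers and stable birational equivalence.
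\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The classification of projective threefolds with a holomorphic 1-form without zeros led Hao and Schreieder to two predictions in arbitrary dimension.

\begin{conjecture}[{\cite[Conj.~1.7, 1.8]{HS21}}]\label{conj}
Let $X$ be a smooth complex projective variety.
\begin{enumerate}[label=\textit{(\Alph*)}]
\item\label{conjA} If $X$ has a holomorphic 1-form without zeros, then $X$ is birational to a smooth projective variety with a smooth morphism to a positive-dimensional abelian variety.
\item\label{conjB} If $\kappa(X)\geq 0$, then every smooth morphism from $X$ to an abelian variety is birational to an analytic fiber bundle.
\end{enumerate}
\end{conjecture}

Both statements hold if $X$ has a good minimal model, by Church \cite{Chu24} and by Hao, Wang and Zhang \cite{HWZ24}; see \cite{PS14, CCH23} for earlier steps. In this case a 1-form without zeros forces a finite \'etale cover of $X$ to be birational to a product with an abelian variety. Pietig \cite{Pie26} proved the K\"ahler version, with a torus fiber bundle in place of the product. Part \ref{conjB} is close to a theorem of Viehweg and Zuo \cite{VZ01}: a smooth projective family over an elliptic curve is birationally isotrivial if its general fiber has a good minimal model. That theorem is in turn a case of Viehweg hyperbolicity \cite{PS17}.

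These results leave out uniruled varieties. Smooth families of uniruled varieties over an elliptic curve need not be isotrivial, since one can blow up a moving point or projectivize a moving vector bundle. Such operations do not change the birational type of the fibers, however. Our first theorem shows that the birational type can move as well.

\begin{theorem}\label{thm_variation}
For every elliptic curve $E$ there is a smooth projective morphism $f\colon X\rightarrow E$ with connected uniruled fibers of dimension $8$ such that, for every $z\in E$, the fiber $X_{z'}$ is stably birational to $X_z$ for only finitely many $z'\in E$.
\end{theorem}

We turn to part \ref{conjA}. Schreieder and Yang \cite{SY22} showed that the birational modification cannot be omitted. In dimension 3 the most general structure theorem, which includes the uniruled case, is stated up to a finite \'etale cover. We quote a part of it.

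\begin{theorem}[{\cite[Thm.~1.4]{Pie25}}]\label{thm_Pietig}
Let $X$ be a compact connected K\"ahler threefold with a holomorphic 1-form without zeros. Then a finite \'etale cover of $X$ is bimeromorphic to a compact K\"ahler manifold $X'$ with a smooth morphism $X'\rightarrow Z$, where $Z\rightarrow B$ is a locally trivial fiber bundle between compact connected K\"ahler manifolds whose fiber is a positive-dimensional torus.
\end{theorem}

One may therefore weaken \ref{conjA} by allowing finite \'etale covers, and weaken it further by allowing products with projective spaces. Our second theorem shows that even this form is false.

\begin{theorem}\label{thm_virtual}
For every $n\geq 9$ there is a smooth projective variety $X$ of dimension $n$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $X$ has a holomorphic 1-form without zeros.
\item\label{thm_virtual_ii} Let $X^+\rightarrow X$ be a connected finite \'etale cover. Let $X'$ be a smooth projective variety that is stably birational to $X^+$, or that admits a rationally connected fibration $X'\dashrightarrow X^+$. Then $X'$ has no smooth morphism to a positive-dimensional abelian variety.
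\end{enumerate}
\end{theorem}

\begin{corollary}
The statement of Theorem \ref{thm_Pietig} fails for projective manifolds of every dimension $n\geq 9$.
\end{corollary}
\begin{proof}
Suppose that $X'\rightarrow Z\rightarrow B$ exists for the variety $X$ of Theorem \ref{thm_virtual}. These three manifolds are K\"ahler and Moishezon, hence projective. The monodromy of $Z\rightarrow B$ acts by automorphisms of a polarized abelian variety, so it becomes trivial on a finite \'etale cover of $B$. As $Z$ is projective, there is a multisection. By \cite[Prop.~2.7(iii)]{Pie25}, the bundle becomes a product over a further finite \'etale cover of $B$. A finite \'etale cover of $X'$ then maps smoothly onto the torus, which contradicts Theorem \ref{thm_virtual}.
\end{proof}

\begin{remark}
We do not claim that the dimensions in our theorems are minimal. We also do not know whether Theorem \ref{thm_variation} holds with $\PP^1$ in place of $E$. Theorem \ref{thm_Pietig} belongs to the proof of Kotschick's conjecture for threefolds. That conjecture was disproved in dimension 5 by Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW26}, and the present paper does not decide it in dimension 4.
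\end{remark}

\subsection{Outline of the argument}
The example of Schreieder and Yang is the blow-up of $E_1\times E_2\times\PP^1$ along $E_1\times\{0\}\times\{0\}$ and $\{0\}\times E_2\times\{\infty\}$. Neither projection to an elliptic curve is smooth. The two degenerations occur at different points, so a general 1-form has no zeros. They disappear on blowing down. We keep this mechanism, but use degenerations that survive on every birational model of every finite \'etale cover.

They come from del Pezzo surfaces of degree 6. Such a surface has two contractions to $\PP^2$ and three conic pencils. In a family these give a double cover and a triple cover of the base, each with a Brauer class; see Blunk \cite{Blu10}, Addington, Hassett, Tschinkel and V\'arilly-Alvarado \cite{AHTV19}, and Kuznetsov \cite{Kuz21}. Simple ramification of either cover produces a node on the fiber, and the two nodes remain distinct where the branch divisors cross. In Section \ref{sec_prelim} we show that if the Brauer class is non-zero, then the ramification obstructs good reduction of every stably birational model.

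In Section \ref{sec_family} we build such a family over $\PP^1\times\PP^1$, where the double cover ramifies in the first variable and the triple cover in the second. It is part of the classical family of del Pezzo surfaces with a fixed anticanonical elliptic curve $D$, cf.\ M\'erindol \cite{Mer82}. Translations of $D$ give an action of $\Z/6$ on it.

In Section \ref{sec_ninefold} we twist the family by a ramified $\Z/6$-cover of a curve $M$ of genus 2 and pull it back to $E_1\times E_2\times M$. The resulting fivefold carries a 1-form that has no zeros outside finitely many fibers over $M$. We make no attempt to control these bad fibers. Instead we take the fiber product over $M$ with a second such fivefold, whose bad fibers lie over other points. On this ninefold $X$ the sum of the two forms has no zeros.

In Section \ref{sec_birational} we prove that the Brauer classes stay non-zero on all finite \'etale covers. This is where the ramification of the twist is used. Both theorems are deduced in Section \ref{sec_main}. If the four elliptic curves are equal, then $X$ maps smoothly to $E$ by the sum of the coordinates, and the relative position of the four branch divisors in a fiber determines the point of $E$ up to finite ambiguity. If they are very general, then each of them is ruled out as the target of a smooth morphism by one of the branch divisors.

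\subsection{Conventions and notation}
Varieties are irreducible, and they are defined over $\C$ unless another field is named. Two varieties are stably birational if they become birational after multiplication with projective spaces, possibly of different dimensions. For a field $k$ we write $G_k$ for the absolute Galois group and $\overline V$ for the base change of a $k$-variety $V$ to an algebraic closure. Throughout, we put
\[
(d_1,e_1):=(2,3),\qquad (d_2,e_2):=(3,2).
\]

\section{Preliminaries}\label{sec_prelim}
\subsection{Rationally connected fibrations}
A dominant rational map between smooth projective varieties is a \emph{rationally connected fibration} if the general fiber of a resolution of it is rationally connected. We use the following standard facts.

\begin{proposition}\label{standard}
Let $\pi\colon X\dashrightarrow Y$ be a rational map between smooth projective varieties.
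\begin{enumerate}[label=(\roman*)]
\item\label{std_morphism} If $Y$ contains no rational curves, then $\pi$ is a morphism \cite[Cor.~1.44]{Deb01}.
\item\label{std_pi1} If $\pi$ is a rationally connected fibration, then it induces an isomorphism of fundamental groups \cite[Thm.~5.2]{Kol93}. Moreover, every morphism from $X$ to a smooth projective variety without rational curves factors through $Y$.
\item\label{std_GHS} A composition of rationally connected fibrations is a rationally connected fibration \cite{GHS03}.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{disjoint}
Let $A$ be an abelian variety, $t\colon A\rightarrow E$ a surjective morphism to an elliptic curve, and $T$ a smooth projective curve. Let $x\colon E\rightarrow\PP^1$ and $T\rightarrow\PP^1$ be finite morphisms with disjoint branch loci. Then $A\times_{\PP^1}T$ is smooth and connected.
\end{lemma}
\begin{proof}
Factor $t$ as $A\rightarrow E'\rightarrow E$, where the first map is smooth with connected fibers and the second is \'etale. It suffices to treat $E'\times_{\PP^1}T$. This curve is smooth, because over each point of $\PP^1$ one of the two covers is \'etale. The intersection of the Galois closures of the two function fields is unramified over $\PP^1$, hence equal to $\C(\PP^1)$. So the function fields are linearly disjoint, and the curve is connected.
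\end{proof}

\subsection{Sextic del Pezzo surfaces}
Let $k$ be a field of characteristic zero and $V$ a smooth projective geometrically integral $k$-variety. The Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{HS_sequence}
\Pic(V)\longrightarrow\Pic(\overline V)^{G_k}\stackrel{\delta_V}{\longrightarrow}\Br(k)\longrightarrow\Br(k(V)),
\end{equation}
and $\delta_V$ commutes with restriction and corestriction for finite extensions of $k$. If an invariant class $\xi$ is effective, then the effective divisors in $\xi$ form a Severi--Brauer variety of class $\pm\delta_V(\xi)$. See \cite[Ch.~5, 7]{CTS21}.

Let $F$ be a smooth del Pezzo surface of degree 6 over $k$. Let $S_1=\{h,h'\}\subset\Pic(\overline F)$ be the classes of the two contractions to $\PP^2$, and let $S_2=\{f_1,f_2,f_3\}$ be the classes of the three conic pencils. Then
\begin{equation}\label{anticanonical}
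h+h'=f_1+f_2+f_3=-K_F.
\end{equation}
Suppose that $G_k$ acts transitively on $S_i$. The field of definition $k_i$ of an element of $S_i$ has degree $d_i$ over $k$. The effective divisors in this class form a Severi--Brauer variety $P_i$ of dimension $e_i-1$ over $k_i$.

\begin{lemma}\label{splitting_field}
Suppose that $G_k$ acts transitively on $S_i$ and that $P_i(k_i)=\varnothing$. Let $V$ be a smooth projective geometrically integral $k$-variety with a dominant rational map $V\dashrightarrow F$. Then the kernel $H\subset G_k$ of the action on $\Pic(\overline V)$ acts trivially on $S_i$.
\end{lemma}
\begin{proof}
Let $\xi\in S_i$ be defined over $k_i$, and put $\beta:=\delta_F(\xi)\in\Br(k_i)$. Then $\beta\neq 0$ and $e_i\beta=0$. By \eqref{anticanonical} we have $\cores(\beta)=\delta_F(-K_F)=0$. It follows that $\beta$ does not come from $\Br(k)$. Indeed, $\beta=\res(\gamma)$ would give $d_i\gamma=\cores(\beta)=0$. Then $d_i\beta=0$, and so $\beta=0$ because $d_i$ and $e_i$ are coprime.

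The class $\beta$ vanishes in $k_i(F)$, hence in $k_i(V)$. By \eqref{HS_sequence}, $\beta=\delta_V(\eta)$ for some $\eta\in\Pic(\overline V)^{G_{k_i}}$. Suppose that $H$ acts non-trivially on $S_i$. Since $H$ is normal and $|S_i|$ is prime, $H$ acts transitively. Thus $G_k=H\cdot G_{k_i}$, and $\eta$ is $G_k$-invariant. But then $\beta$ comes from $\Br(k)$, a contradiction.
\end{proof}

\section{A family of sextic del Pezzo surfaces}\label{sec_family}
Fix a smooth cubic
\[
D=\{\xi_0^3+\xi_1^3+\xi_2^3=3\lambda\xi_0\xi_1\xi_2\}\subset\PP^2,\qquad\lambda\neq 0,
\]
with a flex as origin. For a primitive cube root of unity $\zeta$, the automorphism $(\xi_0:\zeta\xi_1:\zeta^2\xi_2)$ has no fixed point on $D$. It therefore generates a group $\Gamma_3$ of translations of order 3. Choose a group $\Gamma_2$ of translations of order 2 and put $\Gamma:=\Gamma_2\times\Gamma_3$.

Let $C_i:=\Pic^{e_i}(D)$. We identify $C_i$ with $D$ by sending a divisor to the sum of its points. Translation of $D$ by $\tau$ induces translation of $C_i$ by $e_i\tau$. Hence $\Gamma_{e_i}$ acts trivially on $C_i$, and $\Gamma_{d_i}$ acts freely. Define morphisms
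\[
q_i\colon C_i\longrightarrow\PP^1
\]
of degree $d_i$ as follows: $q_1$ is the quotient by $\pm1$, and $q_2:=\xi_1/\xi_0$. Every fiber of $q_2$ is cut out by a line, so its points have sum zero. Since $\lambda\neq 0$, no fiber of $q_2$ is a triple point.

The action of $\Gamma$ descends along $q_i$. We choose the coordinate on the target so that $\Gamma$ acts by multiplication with a character $\chi_i$, whose kernel is $\Gamma_{e_i}$. The branch locus $\Delta_i$ of $q_i$ is $\Gamma$-invariant. It lies in $\C^*$, because the fibers over $0$ and $\infty$ are free orbits of $\Gamma_{d_i}$.

\begin{proposition}\label{family}
There is a smooth projective fourfold $\cF$ with an action of $\Gamma$ and an equivariant morphism $p=(p_1,p_2)\colon\cF\rightarrow\PP^1\times\PP^1$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{family_generic} Over $Q:=(\PP^1\setminus\Delta_1)\times(\PP^1\setminus\Delta_2)$, the morphism $p$ is a smooth family of sextic del Pezzo surfaces. It contains $D\times Q$ equivariantly as a relative anticanonical divisor. On the fiber over $(y_1,y_2)$, restriction to $D$ gives a bijection $S_i\rightarrow q_i^{-1}(y_i)$ and identifies the corresponding complete linear systems.
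\item\label{family_product} For every critical point of $p$ there is an $i\in\{1,2\}$ such that the point lies in $p_i^{-1}(\Delta_i)$ and has an analytic neighborhood $V\times\mathbb D$ on which $p_i$ factors through $V$ and $p_{3-i}$ is the projection onto a disc $\mathbb D\subset\PP^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a family over $B:=C_1\times\PP^1$.} Each $a\in C_1$ embeds $D$ as a cubic in the plane $\Pi_a$ dual to the linear system $|a|$. These planes form a $\Gamma$-equivariant $\PP^2$-bundle over $C_1$. For $(a,y)\in B$ write $q_2^{-1}(y)=\{b_1,b_2,b_3\}$ with multiplicities. Let $Z_{a,y}\subset D$ be the divisor with points $a-b_1$, $a-b_2$, $a-b_3$. The total space
\[
\{(c,a,y)\in D\times B\mid q_2(a-c)=y\}
\]
of these divisors is $\Gamma$-invariant and flat over $B$. Blow it up in the $\PP^2$-bundle over $B$. The center is a relative local complete intersection, so we get a flat equivariant family $\cG\rightarrow B$ with fibers $\mathrm{Bl}_{Z_{a,y}}\Pi_a$. The strict transform of $D\times B$ is a relative anticanonical divisor.

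The fiber is a smooth sextic del Pezzo surface except in the following two cases, which can occur together.
\begin{enumerate}[label=(\arabic*)]
\item $Z_{a,y}$ lies on a line. Its points have sum $3a$, so this means $3a=a$, that is, $q_1(a)\in\Delta_1$. The strict transform of the line is then a $(-2)$-curve.
\item $Z_{a,y}$ has a double point, that is, $y\in\Delta_2$. The fiber then has one node.
\end{enumerate}
If both occur, the $(-2)$-curve misses the node. Indeed, in local coordinates $(v,w)$ at the double point the center is $(v^2,w)$ and the line is $w=0$. The node lies only in the chart $v^2=ww'$, which does not meet the strict transform of the line.

In all cases the anticanonical class is nef and big, and the only curve of anticanonical degree zero is the one in (1). The higher cohomology of the anticanonical powers vanishes. So the relative anticanonical model $\cF'\rightarrow B$ is flat, and its fibers are the anticanonical models of the fibers of $\cG$. Its critical locus is a disjoint union $\Sigma_1\sqcup\Sigma_2$ of closed sets, where $\Sigma_i$ consists of one node in each fiber of type $(i)$.

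\emph{Step 2: the Cremona involution.} Let $B^\circ\subset B$ be the locus of smooth fibers and let $(a,y)\in B^\circ$. Let $h$ be the class of a line in $\Pi_a$ and $f_j$ the pencil of lines through $a-b_j$. The restrictions to $D$ are
\[
h|_D=a,\qquad h'|_D=2a-3a=-a,\qquad f_j|_D=b_j.
\]
Restriction of sections is injective in each case, hence bijective for dimension reasons. The system $|h'|$ contracts the three lines that join two points of $Z_{a,y}$. The line through $a-b_j$ and $a-b_l$ meets $D$ again in
\[
a-(a-b_j)-(a-b_l)=-a-b_m,\qquad\{j,l,m\}=\{1,2,3\}.
\]
So $|h'|$ exhibits the fiber as $\mathrm{Bl}_{Z_{-a,y}}\Pi_{-a}$. We obtain an isomorphism $\cF'_{a,y}\cong\cF'_{-a,y}$ that is the identity on $D$. It is the only such isomorphism: an automorphism that is the identity on $D$ preserves $h$, as $a\neq-a$, and so comes from a projectivity fixing a cubic pointwise. Therefore these isomorphisms define an involution $\iota$ of $\cF'|_{B^\circ}$ over $(a,y)\mapsto(-a,y)$, and $\iota$ commutes with $\Gamma$.

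We claim that $\iota$ extends to $\cF'$ and acts trivially on the fibers with $2a=0$.

Over $\{2a\neq 0\}$ the ideal of $Z_{a,y}$ is generated by conics. Thus $(h,h')$ embeds $\cF'$ in the bundle with fibers $\Pi_a\times\Pi_{-a}$. Over $B^\circ$ the involution $\iota$ is the exchange of the two factors, so it extends over $\{2a\neq 0\}$.

Over $\{y\notin\Delta_2\}$ we order the $b_j$ by an \'etale base change in $y$. The three pencils then embed $\cF'$ in the bundle with fibers $\prod_j|b_j|^\vee\cong(\PP^1)^3$. This includes the collinear case, where the image is the closure of the affine plane $\{v_1+v_2+v_3=0\}$, a surface with a single node. The ambient bundle does not depend on $a$. The images of $\cF'$ and of its pullback under $a\mapsto-a$ agree over $B^\circ$, and hence agree everywhere. So $\iota$ extends over $\{y\notin\Delta_2\}$ and is trivial there on the fibers with $2a=0$.

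Only finitely many points of $B$ remain. The action of $\iota$ on the locally free graded pieces of the relative anticanonical algebra extends across them. By continuity it is trivial on the fibers over all of $\{2a=0\}$. This proves the claim.

\emph{Step 3: descent.} By the claim, the relative anticanonical algebra descends along the double cover $q_1\times\mathrm{id}\colon B\rightarrow\PP^1\times\PP^1$. Hence $\cF'$ is the pullback of a flat projective $\Gamma$-equivariant family $\cF''\rightarrow\PP^1\times\PP^1$. It satisfies \ref{family_generic} by Step 2.

Consider a point in the image of $\Sigma_i$, and choose local coordinates $y_1,y_2$ on the two factors, centered at its image. As the point is a node of its fiber, $\cF''$ has a local equation
\[
v_1v_2+v_3^2=g(y_1,y_2).
\]
The node persists exactly over $\{y_i=0\}$, since $\Sigma_1\cap\Sigma_2=\varnothing$. Thus $g$ is a unit times $y_i^r$ for some $r\geq 1$, and after rescaling the $v_j$ we have $g=y_i^r$. This equation does not involve $y_{3-i}$. Blowing up the singular locus repeatedly, if there is one, resolves $\cF''$ equivariantly and preserves this local product structure. The result is $\cF$.
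\end{proof}

\section{The ninefolds}\label{sec_ninefold}
Let $N\rightarrow\PP^1$ be the $\Gamma$-cover of the $s$-line given by
\[
u_1^2=s,\qquad u_2^3=1-s,
\]
where $\Gamma$ acts on the coordinate $u_i$ by $\chi_i$. The points over $s=0$ have stabilizer $\Gamma_2$, and the points over $s=1$ have stabilizer $\Gamma_3$.

\begin{construction}\label{fivefold}
For $i=1,2$ let $E_i$ be an elliptic curve. Let $x_i\colon E_i\rightarrow\PP^1$ be a morphism of degree 2 whose branch values lie in $\C^*\setminus\Delta_i$. Let $U\subset\C\setminus\{0,1\}$ be the set of those $s$ for which $u_ix_i\colon E_i\rightarrow\PP^1$ is unramified over $\Delta_i$ for $i=1,2$. Its complement in $\PP^1$ consists of $0,1,\infty$ and the finitely many numbers
\begin{equation}\label{bad_values}
(c_1/b_1)^2,\qquad 1-(c_2/b_2)^3,
\end{equation}
where $c_i\in\Delta_i$ and $b_i$ is a branch value of $x_i$. Let $N_U\subset N$ be the preimage of $U$. Pull $\cF$ back along the equivariant morphism
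\[
(u_1x_1,u_2x_2)\colon E_1\times E_2\times N_U\longrightarrow\PP^1\times\PP^1,
\]
where $\Gamma$ acts trivially on the $E_i$. The quotient by the free action of $\Gamma$ is a projective family $W_U\rightarrow E_1\times E_2\times U$.
\end{construction}

\begin{lemma}\label{no_zeros_fiber}
The morphism $W_U\rightarrow U$ is smooth. If $\omega_i\in H^0(E_i,\Omega^1_{E_i})$ are non-zero, then the restriction of $\omega_1+\omega_2$ to any of its fibers has no zeros.
\end{lemma}
\begin{proof}
We may work over $N_U$. Both assertions are clear at points where the family is smooth over $E_1\times E_2\times N_U$. At any other point let $i$ and $V\times\mathbb D$ be as in Proposition \ref{family}\ref{family_product}. By the definition of $U$, the function $u_ix_i$ is a local coordinate on $E_i$ relative to $N_U$. So the total space is locally the product of $V$, an open subset of $E_{3-i}$ and an open subset of $N_U$. In particular it is smooth over $N_U$. The form $\omega_1+\omega_2$ restricts to $\omega_{3-i}$ on the second factor.
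\end{proof}

Choose a smooth projective compactification $W\rightarrow E_1\times E_2\times\PP^1$ of $W_U$. The fibers of $W\rightarrow\PP^1$ are connected, since the general fiber is.

\begin{construction}\label{ninefold}
Let $M$ be a curve of genus 2 and let $E_1,\ldots,E_4$ be elliptic curves. Choose two morphisms $s,s'\colon M\rightarrow\PP^1$ of degree 2, which necessarily differ by an automorphism of $\PP^1$. Apply Construction \ref{fivefold} to $(E_1,E_2)$ to get $W$ and $U$, and to $(E_3,E_4)$ to get $W'$ and $U'$. We require that the three finite sets
\begin{equation}\label{three_sets}
s^{-1}(\PP^1\setminus U),\qquad (s')^{-1}(\PP^1\setminus U'),\qquad\{\text{Weierstrass points of }M\}
\end{equation}
are pairwise disjoint. To achieve this, first choose general coordinates for $s$ and $s'$. Then replace $x_1,\ldots,x_4$ by general scalar multiples, which moves the values \eqref{bad_values} away from any given finite set. Define
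\[
X:=W\times_{\PP^1,s}M\times_{s',\PP^1}W'\longrightarrow E_1\times E_2\times E_3\times E_4\times M.
\]
\end{construction}

\begin{proposition}\label{no_zeros}
$X$ is a smooth projective variety of dimension $9$, and its general fiber over $E_1\times\cdots\times E_4\times M$ is a product of two sextic del Pezzo surfaces. For non-zero forms $\omega_i$ on $E_i$, the form $\omega:=\omega_1+\omega_2+\omega_3+\omega_4$ has no zeros on $X$.
\end{proposition}
\begin{proof}
Consider a point of $X$ over $m\in M$. By \eqref{three_sets} we have $s(m)\in U$ or $s'(m)\in U'$, and by symmetry we assume the former. The scheme $M\times_{s',\PP^1}W'$ is smooth, because $s'$ is \'etale over $\PP^1\setminus U'$ and $W'$ is smooth over $U'$. By Lemma \ref{no_zeros_fiber}, the projection $X\rightarrow M\times_{s',\PP^1}W'$ is smooth at the given point. So $X$ is smooth of dimension 9 there. On the fiber of this projection, $\omega$ restricts to $\omega_1+\omega_2$, which has no zeros by the same lemma. Finally, $X$ is connected because $X\rightarrow M$ has connected fibers.
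\end{proof}

For $i=1,2$ let $R_i\subset E_i\times M$ be the closure of
\[
\{(t,m)\mid s(m)\in U,\ u_ix_i(t)\in\Delta_i\}.
\]
Here $u_i$ is evaluated at any point of $N$ over $s(m)$; the choice does not matter, as $\Delta_i$ is $\Gamma$-invariant. Define $R_3$ and $R_4$ in the same way, using $s'$ and $U'$. Each $R_i$ is a curve that is finite over $M$. Over $s^{-1}(U)\cap(s')^{-1}(U')$, the morphism $X\rightarrow E_1\times\cdots\times E_4\times M$ is smooth outside the preimages of the $R_i$.

\begin{lemma}\label{tangent}
Each curve $R_i$ has a smooth point at which its conormal line is spanned by $\omega_i$.
\end{lemma}
\begin{proof}
Let $m$ be a Weierstrass point and $(t,m)\in R_1$. By \eqref{three_sets} we have $s(m)\in U$. Near $(t,m)$ the curve is therefore given by $u_1x_1=c$, where $c\in\Delta_1$, the function $u_1$ is a holomorphic unit depending only on $s$, and $dx_1\neq 0$ at $t$. Since $ds$ vanishes at $m$, the differential of $u_1x_1$ at $(t,m)$ is a non-zero multiple of $\omega_1$. The other indices are treated in the same way.
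\end{proof}

\section{Birational geometric aspects}\label{sec_birational}
We keep the data of Construction \ref{ninefold}. Let $M'\rightarrow M$ be a connected finite \'etale cover. Let $A$ be an abelian variety with surjective morphisms $t_i\colon A\rightarrow E_i$ for $i=1,\ldots,4$. We do not assume that the $t_i$ are homomorphisms, nor that they are jointly surjective. Put
\[
Y:=A\times M',\qquad k:=\C(Y),
\]
and let $R_{i,Y}\subset Y$ be the preimage of $R_i$ under the smooth morphism $Y\rightarrow E_i\times M$. The generic fiber of the pullback of $X$ to $Y$ is a product $F\times F'$ of smooth sextic del Pezzo surfaces over $k$, which come from $W$ and $W'$.

\begin{definition}
A morphism $\pi\colon X'\rightarrow Y$ from a smooth projective variety is \emph{admissible} if it is a rationally connected fibration whose generic fiber has a dominant rational map to $F\times F'$ over $k$.
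\end{definition}

\begin{proposition}\label{essential}
Let $\pi\colon X'\rightarrow Y$ be admissible, and let $R$ be an irreducible component of $R_{i,Y}$ for some $i\in\{1,\ldots,4\}$. Then $\pi$ is not smooth over the generic point of $R$.
\end{proposition}

The main step is to verify the hypotheses of Lemma \ref{splitting_field}. We specialize a rational point to a fixed point, in the spirit of Koll\'ar and Szab\'o \cite[Appendix]{RY00}.

\begin{lemma}\label{no_points}
Let $i\in\{1,2\}$. For the surface $F$, the group $G_k$ acts transitively on $S_i$, the extension $k_i/k$ is ramified along every component of $R_{i,Y}$, and $P_i(k_i)=\varnothing$.
\end{lemma}
\begin{proof}
Write $e:=e_i$. Let $N'$ be the normalization of $M'\times_{\PP^1}N$. By \eqref{three_sets}, the map $M'\rightarrow\PP^1$ is \'etale over $0$ and $1$. So the $\Gamma$-cover $N'\rightarrow M'$ has points with stabilizer $\Gamma_2$ and points with stabilizer $\Gamma_3$. In particular $N'$ is connected. Choose $\nu\in N'$ over $s=1$ if $i=1$, and over $s=0$ if $i=2$, such that $u_i(\nu)=1$. The stabilizer of $\nu$ is $\Gamma_e$.

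Let $N'_i\subset N'$ be the open set on which $u_i$ is a unit, and put
\[
Y_i:=\{(\alpha,\nu',c)\in A\times N'_i\times C_i\mid u_i(\nu')\,x_i(t_i(\alpha))=q_i(c)\}.
\]
This is a $\Gamma$-equivariant finite flat cover of $A\times N'_i$ of degree $d_i$. Its fiber over $\nu$ is
\[
Z:=A\times_{\PP^1}C_i,
\]
formed with respect to $x_i\circ t_i$ and $q_i$. The branch values of $x_i$ lie outside $\Delta_i$, so $Z$ is smooth and connected by Lemma \ref{disjoint}. Hence $Y_i$ is smooth along $Z$. Every component of $Y_i$ surjects onto $A\times N'_i$ and so meets $Z$. Therefore $Y_i$ is irreducible.

The surface $F$ is obtained from the pullback of $\cF$ to $\C(A\times N')$ by descent along $\Gamma$. By Proposition \ref{family}\ref{family_generic}, the $G_k$-set $S_i$ thus corresponds to $\C(Y_i)^\Gamma$. This is a field, so the action is transitive and $k_i=\C(Y_i)^\Gamma$. Over the generic points of $R_{i,Y}$, the cover $A\times N'\rightarrow Y$ is \'etale and the map $u_i\cdot(x_i\circ t_i)$ to $\PP^1$ is smooth with value in $\Delta_i$. Hence $k_i/k$ is ramified there.

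Suppose that $P_i$ has a $k_i$-point. By Proposition \ref{family}\ref{family_generic}, it gives a $\Gamma$-equivariant rational map
\[
\sigma\colon Y_i\dashrightarrow\Sym^e(D)
\]
over $C_i=\Pic^e(D)$. As $Y_i$ is smooth along the divisor $Z$, the map $\sigma$ is defined at the generic point of $Z$. The group $\Gamma_e$ fixes $\nu$ and acts trivially on $A$ and on $C_i$, so it fixes $Z$ pointwise. Thus $\sigma$ maps the generic point of $Z$ into the fixed locus of $\Gamma_e$ in $\Sym^e(D)$.

An invariant effective divisor of degree $e$ is a single orbit. The fixed locus is therefore the connected curve $T:=D/\Gamma_e$. Up to translation, the map $T\rightarrow C_i$ is induced by multiplication with $e$, so it is \'etale of degree $e$. We have found a rational section of the degree $e$ cover
\[
A\times_{\PP^1}T=Z\times_{C_i}T\longrightarrow Z.
\]
But $T\rightarrow\PP^1$ has branch locus $\Delta_i$, so $A\times_{\PP^1}T$ is irreducible by Lemma \ref{disjoint}. This is a contradiction, since $e>1$.
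\end{proof}

\begin{proof}[Proof of Proposition \ref{essential}]
By symmetry we assume $i\in\{1,2\}$. Let $V$ be the generic fiber of $\pi$, and suppose that $\pi$ is smooth over the generic point of $R$. By smooth and proper base change, the inertia groups of $R$ act trivially on $H^2_{\textup{\'et}}(\overline V,\Z_\ell(1))$. Since $\overline V$ is rationally connected, $\Pic(\overline V)$ is a finitely generated free abelian group, and it embeds into this cohomology group. By Lemmas \ref{splitting_field} and \ref{no_points}, the inertia groups then act trivially on $S_i$. This contradicts the ramification of $k_i/k$ along $R$.
\end{proof}

\begin{corollary}\label{zeros}
If $\pi\colon X'\rightarrow Y$ is admissible, then $\pi^*t_i^*\omega_i$ has a zero for each $i=1,\ldots,4$.
\end{corollary}
\begin{proof}
Since $\pi$ is proper, the set
\[
\Lambda:=\{(y,\theta)\in T^*Y\mid\theta\circ d\pi_{x}=0\text{ for some }x\in\pi^{-1}(y)\}
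\]
is closed. By Lemma \ref{tangent}, some component $R$ of $R_{i,Y}$ has a smooth point with conormal line spanned by $t_i^*\omega_i$. Suppose that $\pi^*t_i^*\omega_i$ has no zeros. Then this line is not contained in $\Lambda$. So the same holds for the conormal lines at all points of a dense smooth open subset $R^\circ\subset R$. In other words, $\pi$ is transverse to $R^\circ$, and $\pi^{-1}(R^\circ)$ is smooth.

By generic smoothness we may shrink $R^\circ$ so that $\pi^{-1}(R^\circ)\rightarrow R^\circ$ is smooth. At every point over $R^\circ$, the image of $d\pi$ then contains the tangent space of $R^\circ$ and is transverse to it. Hence $\pi$ is smooth over $R^\circ$, which contradicts Proposition \ref{essential}.
\end{proof}

\section{Main results}\label{sec_main}
\begin{proof}[Proof of Theorem \ref{thm_variation}]
Choose a curve $M$ of genus 2 with simple Jacobian, and apply Construction \ref{ninefold} with $E_1=\cdots=E_4=E$. Let $t_i\colon E^4\rightarrow E$ be the projections and put
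\[
f:=t_1+t_2+t_3+t_4\colon X\longrightarrow E.
\]
By Proposition \ref{no_zeros}, $f$ is smooth. For $z\in E$ let $A_z:=\{t_1+\cdots+t_4=z\}\cong E^3$ and $Y_z:=A_z\times M$. The fiber $X_z$ is the pullback of $X$ to $Y_z$. It is connected, because $X\rightarrow E^4\times M$ has connected fibers. Each $t_i$ is surjective on $A_z$ with connected fibers. So Section \ref{sec_birational} applies to $Y_z$, and $X_z\rightarrow Y_z$ is admissible. In particular $X_z$ is uniruled.

We first define a finite subset of $E$ that does not depend on $z$. Fix $m\in M$. Let $\Phi\subset E$ be the set of all $w$ such that $(w,\gamma(m))\in R_j$ for some $j\in\{1,\ldots,4\}$ and some $\gamma\in\Aut(M)$. It is finite, because $\Aut(M)$ is finite and each $R_j$ is finite over $M$.

Suppose that $X_z\times\PP^r$ is birational to $X_{z'}\times\PP^r$. The varieties $Y_z$ and $Y_{z'}$ contain no rational curves. By Proposition \ref{standard}, the birational map lies over an isomorphism $g\colon Y_z\rightarrow Y_{z'}$. All morphisms $E^3\rightarrow M$ and $M\rightarrow E^3$ are constant. Hence $g=g_A\times\gamma$ for an isomorphism $g_A\colon A_z\rightarrow A_{z'}$ and some $\gamma\in\Aut(M)$.

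The composition of $X_{z'}\times\PP^r\rightarrow Y_{z'}$ with $g^{-1}$ is admissible over $Y_z$. By Proposition \ref{essential}, $g$ maps each component of $R_{i,Y_z}$ to a divisor over whose generic point $X_{z'}\rightarrow Y_{z'}$ is not smooth. This divisor dominates $M$, so it is a component of some $R_{j,Y_{z'}}$.

For each $i$ choose $w_i\in\Phi$ with $(w_i,m)\in R_i$. The irreducible surface $\{t_i=w_i\}\times\{m\}$ lies in $R_{i,Y_z}$. So there are an index $\rho(i)$ and a point $w'_i\in\Phi$ with
\[
g_A(\{t_i=w_i\})=\{t_{\rho(i)}=w'_i\}.
\]
The map $t_{\rho(i)}\circ g_A$ is a homomorphism up to translation, and it is constant on one fiber of $t_i$. It therefore factors through $t_i$. It is also surjective with connected fibers, which gives
\begin{equation}\label{affine}
t_{\rho(i)}\circ g_A=\varepsilon_i(t_i-w_i)+w'_i\qquad\text{for some }\varepsilon_i\in\Aut(E,0).
\end{equation}
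No two of the $t_i$ have the same fibers on $A_z$, so $\rho$ is a permutation. Sum \eqref{affine} over $i$ and evaluate at $(z,0,0,0)\in A_z$. We obtain
\[
z'=\varepsilon_1(z)+\sum_{i=1}^4\bigl(w'_i-\varepsilon_i(w_i)\bigr).
\]
Since $\Phi$ and $\Aut(E,0)$ are finite, this leaves finitely many possibilities for $z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_virtual}]
It suffices to treat $n=9$, since $X\times\PP^{n-9}$ then has the required properties by Proposition \ref{standard}. If $X'$ is stably birational to $X^+$, then some $X'\times\PP^r$ admits a rationally connected fibration over $X^+$. So we only need to consider the second alternative in \ref{thm_virtual_ii}.

Fix a curve $M$ of genus 2. The Jacobians of its finite \'etale covers have only countably many elliptic quotients up to isomorphism. We can hence choose pairwise non-isogenous elliptic curves $E_1,\ldots,E_4$ such that
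\begin{equation}\label{no_homs}
\Hom(\Jac(M'),E_i)=0
\end{equation}
for all $i$ and all connected finite \'etale covers $M'\rightarrow M$. Let $X$ be given by Construction \ref{ninefold}. It has a holomorphic 1-form without zeros by Proposition \ref{no_zeros}.

Let $X'\dashrightarrow X^+$ be a rationally connected fibration, and suppose that $\varphi\colon X'\rightarrow A_0$ is a smooth morphism to a positive-dimensional abelian variety. After composing with a quotient map, we may assume that $A_0$ is simple.

Put $A:=E_1\times\cdots\times E_4$. By Proposition \ref{standard}\ref{std_pi1}, the group $\pi_1(X')=\pi_1(X^+)$ has finite index in $\pi_1(X)=\pi_1(A)\times\pi_1(M)$. It thus contains $l\cdot\pi_1(A)\times\pi_1(M')$ for some $l\geq 1$ and some connected finite \'etale cover $M'\rightarrow M$. Replace $X'$ and $X^+$ by the corresponding covers; the morphism $\varphi$ remains smooth. Now $X^+$ is the pullback of $X$ to $Y:=A\times M'$, where $t_i\colon A\rightarrow E_i$ is $l$ times the projection. By Proposition \ref{standard}, the composition $\pi\colon X'\dashrightarrow X^+\rightarrow Y$ is an admissible morphism, and $\varphi$ factors through $Y$.

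Up to translation, $\varphi$ is therefore induced by a non-zero homomorphism
\[
E_1\times\cdots\times E_4\times\Jac(M')\longrightarrow A_0.
\]
Suppose that it is non-zero on some $E_i$. Then $A_0$ is isogenous to $E_i$. By \eqref{no_homs} and the choice of the $E_j$, the homomorphism vanishes on all other factors. The smoothness of $\varphi$ then says that $\pi^*t_i^*\omega_i$ has no zeros, which contradicts Corollary \ref{zeros}. So the homomorphism vanishes on every $E_i$, and $\varphi$ factors through $M'$. But every holomorphic 1-form on $M'$ has a zero, since $M'$ has genus at least 2. Thus $\varphi$ is not smooth, and this contradiction completes the proof.
\end{proof}

\end{document}
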